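\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\p{\partial}\def\ve{\varepsilon}\def\ls{\lesssim}
\def\cC{\mathcal C}\def\cS{\mathcal S}\def\cD{\mathcal D}\def\cK{\mathcal K}
\def\cE{\mathcal E}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cL{\mathcal L}
\def\cN{\mathcal N}\def\sd{\mathsf d}\def\fa{\mathfrak a}\def\fh{\mathfrak h}
\def\Err{\mathrm{Err}}\def\dive{\operatorname{div}}
\def\ash{\operatorname{arcsinh}}\def\ach{\operatorname{arccosh}}
\newcommand{\w}[1]{\langle #1\rangle}

\title{Codimension one stability of the 2-D catenoid for the relativistic membrane equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

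\begin{document}
\maketitle

\begin{abstract}
The catenoid is a static solution of the relativistic membrane equation with one unstable mode. Its codimension one stability without symmetry is known in dimensions $n\ge3$. For the classical catenoid, $n=2$, it has been established only under rotation and reflection symmetry. We prove it for $n=2$ and arbitrary small compactly supported perturbations. The solution converges uniformly to a moving translate of the catenoid. The velocity of the neck tends to zero like $1/\log t$, so that for generic data the neck escapes to infinity like $t/\log t$. The main ingredients are pointwise estimates for differentiated solutions of 2-D wave equations outside the moving neck, a local energy estimate showing that the neck varies slowly, and Volterra equations for its position and size.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results and remarks}

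We study timelike hypersurfaces $\Sigma=\bigcup_t\{t\}\times\cS_t$ of $\R^{1+3}$ with vanishing mean curvature. Points of $\R^3$ are written $(x,z)$ with $x\in\R^2$, and vectors of $\R^2$ are regarded as horizontal vectors of $\R^3$. The catenoid $\cC$ and its unit normal are
\[
X_0=(r\omega,\ash y),\qquad \nu=(\nu',\nu_3)=r^{-1}(\omega,-y),\qquad r=\sqrt{1+y^2},\quad\omega=(\cos\theta,\sin\theta).
\]
Its metric is $dy^2+r^2d\theta^2$, with area element $dA$, and $\R\times\cC$ is a static solution. With $X$ the position vector of $\Sigma$, we consider the Cauchy problem
\begin{equation}\label{HV}
\Box_\Sigma X=0,\qquad X|_{t=0}=(0,X_0+\phi_0\nu),\qquad \p_tX|_{t=0}=(1,(\phi_1+\fa g)\nu).
\end{equation}
The linearized equation is $\p_t^2\phi+H\phi=0$, where $H=-\Delta_\cC-2r^{-4}$. The operator $H$ has exactly one negative eigenvalue $-\mu^2$. It is simple, and its normalized eigenfunction $\varphi_\mu=\varphi_\mu(y)$ is positive and decays exponentially \cite{FC,DKSW}. In \eqref{HV}, $g=g(y)\in C_0^\infty$ is fixed with $\int g\varphi_\mu\,dA=1$, and $\fa$ is a real parameter. We write $D=(\p_t,\p_y,r^{-1}\p_\theta)$.

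\begin{theorem}\label{thm1}
There is an integer $N_0$ such that for every $R_0\ge1$ there are $\ve_0,C>0$ with the following property. Let $\phi_0,\phi_1\in C^\infty(\cC)$ be supported in $\{|y|\le R_0\}$, and let
\[
\|\phi_0\|_{H^{N_0+1}}+\|\phi_1\|_{H^{N_0}}\le\ve\le\ve_0 .
\]
Then for some $\fa$ with $|\fa|\le C\ve$, problem \eqref{HV} has a smooth solution for all $t\ge0$. It has the form $\cS_t=\{\xi(t)+X_0+\phi(t,\cdot)\nu\}$ with $\xi(t)\in\R^2$, and
\begin{equation}\label{main}
\sup_\cC\big(|\phi|+|D\phi|\big)+|\dot\xi|\le\frac{C\ve}{\log(2+t)},\qquad
|\ddot\xi|\le\frac{C\ve}{(2+t)\log^2(2+t)} .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
For the solution in Theorem \ref{thm1}, the limit $p=\lim_{t\to\infty}\dot\xi(t)\log t$ exists, and
\begin{equation}\label{drift}
\xi(t)=(p+o(1))\frac t{\log t},\qquad \Big|p-\frac1{2\pi}\int_\cC\phi_1\nu'\,dA\Big|\le C\ve^2 .
\end{equation}
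Moreover, there are functions $\lambda,h$ with $|\lambda-1|\le C\ve\log^{-2}(2+t)$ and $|h|\le C\ve(1+t)^{-1/3}$ such that the following holds. The part of $\cS_t$ in the ball of radius $5$ about $\xi(t)$ lies within $C\ve(1+t)^{-9/10}$ of the catenoid with center $(\xi(t),h(t))$ and waist radius $\lambda(t)$, Lorentz contracted according to the velocity $\dot\xi(t)$.
\end{theorem}

\begin{remark}
The one parameter $\fa$ corresponds to the growing solution $e^{\mu t}\varphi_\mu$. No symmetry and no moment condition is imposed on the data. As in \cite{OS}, codimension one is meant in the sense of Theorem \ref{thm1}: we do not prove that $\fa$ is unique or depends regularly on the data.
\end{remark}

\begin{remark}
For the 3-D catenoid the solution approaches one fixed boosted and translated catenoid \cite{OS}. By \eqref{drift}, this fails in two dimensions whenever $|\int\phi_1\nu'\,dA|>2\pi C\ve^2$, since then $\dot\xi\to0$ while $|\xi|\to\infty$. For such data the rate in \eqref{main} for $\dot\xi$ is sharp. The reason is that the part of $\cC$ which the neck has set in motion by time $t$ has inertial mass about $2\pi\log t$.
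\end{remark}

\subsection{Previous results and sketches of proofs}

Small perturbations of a hyperplane were treated by Brendle \cite{Br} and Lindblad \cite{Li}. In two dimensions this rests on the cubic null condition, see also \cite{Al}. For the catenoid of dimension $n$ in $\R^{1+(n+1)}$, the following is known.

\medskip
$\bullet$ For $n=2$, Krieger and Lindblad \cite{KL} controlled radial perturbations supported far from the neck until they reach the neck. Donninger, Krieger, Szeftel and Wong \cite{DKSW} proved codimension one stability for perturbations invariant under all rotations about the axis and under $z\mapsto-z$. These symmetries remove both the trapping and the zero resonances of $H$. The problem without rotational symmetry is raised there.

\medskip
$\bullet$ For $n\ge3$, codimension one stability without symmetry was proved by L\"uhrmann, Oh and Shahshahani \cite{LOS} ($n\ge5$), Oh and Shahshahani \cite{OS} ($n=3$) and Tang \cite{Ta} ($n=4$).

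\begin{center}
\renewcommand\arraystretch{1.3}
\begin{tabular}{|c|c|c|}
\hline
Dimension & Perturbations & Codimension one stability\\\hline
$n\ge5$ & general & \cite{LOS}\\\hline
$n=3,4$ & general & \cite{OS,Ta}\\\hline
$n=2$ & rotation and reflection symmetric & \cite{DKSW}\\\hline
$n=2$ & general & Theorem \ref{thm1}\\\hline
\end{tabular}
\end{center}

For $n\ge3$ the horizontal translations give $L^2$ eigenfunctions of $H$. The proofs in \cite{LOS,OS} impose orthogonality to them and need an acceleration that is twice integrable in time. For $n=2$ the functions $\nu'=\omega/r$ are not in $L^2$, and the acceleration is barely integrable once.

Our starting point is the work of Hou, Yin and Yuan \cite{HYY} on 2-D quasilinear wave equations outside a fixed obstacle (see also \cite{HYY0,Ku}). There the solution itself decays too slowly near the obstacle. However, a differentiated solution satisfies an equation with source in divergence form, and after a cutoff reduction to the Cauchy problem it is seen to decay better. This gain is what closes the energy estimate for the time derivatives. We use the same idea, with the neck as an obstacle whose motion is unknown. The proof has four steps.

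First, away from the neck we write each sheet as a graph. We subtract the retarded field of a point charge that follows the neck, and a short range term. The remainder $\Psi$ is a good unknown whose gradient gains a power of the distance from the neck. The bootstrap uses only this gradient.

Second, on time intervals of length $t^{1/50}$ we pass to the rest frame of the neck. There the equation is linear up to negligible errors, and almost no radiation comes in. A local energy estimate then shows that high time derivatives are smaller by a power of $t$, apart from the unstable mode. This step needs only a polynomial bound for the resolvent at zero energy.

Third, we match the two descriptions at an intermediate radius. This gives, roughly,
\[
\int_1^\infty\frac{\ddot\xi(t-u)}u\,du+c\,\ddot\xi(t)=O\Big(\frac\ve{t\log^2t}\Big),
\]
and a similar equation for the size of the neck. These equations yield the logarithmic rates.

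Fourth, the highest order energy is estimated by commuting only with $\p_t$ in a frame that moves with the neck. It grows polynomially. By interpolation, the derivatives lost in the other steps, including those lost to trapping, cost only a tiny power of $t$.

Several further tools are borrowed. The normal graph gauge is that of \cite{DKSW}, and modulation combined with shooting is the scheme of \cite{LOS,OS}. The factorization \eqref{darboux} is a Darboux transform, as in \cite{OS}. The multiplier in Lemma \ref{lem:LE} is of Morawetz type, cf. \cite{BS}. Lemma \ref{lem:LW} uses the classical Li\'enard--Wiechert formula. Modulation equations with a kernel $1/u$ appear in \cite{DPW,Pi}, and interpolation between decaying low norms and growing high norms goes back to \cite{Kl}.

Section \ref{s2} contains the estimates in the plane, and Section \ref{s3} those for the linearized equation on $\cC$. The bootstrap is set up in Section \ref{s4}. The neck is analyzed in Section \ref{s5}, and the theorems are proved in Section \ref{s6}.

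\medskip\noindent\textbf{Notations:}
\begin{itemize}
\item On $\R^{1+2}$: $\p=(\p_t,\nabla)$, $\Box=\p_t^2-\Delta$, $\bar\p_i=\p_i+\frac{x_i}{|x|}\p_t$, $U=t-|x|$, $\rho=\w{x-\xi(t)}$, and $E$ is the forward fundamental solution of $\Box$.
\item $\chi_{[a,b]}$ is a smooth cutoff equal to $0$ on $(-\infty,a]$ and to $1$ on $[b,\infty)$.
\item $\beta(t)=1/(t\log^2t)$.
\item $|f|_k$ is the $C^k$ norm of $f$ on the spacetime unit ball about the given point, intersected with the domain of $f$. On $\R\times\cC$ it is defined with $D$.
\item $|f|_*$ means $|f|_k$ with $k$ bounded by an absolute constant. In each lemma, the $k$ in the hypotheses may exceed the $k$ in the conclusion by an absolute amount. We write $f=O_*(w)$ if $|f|_*\ls w$.
\item $t^{0+}$ is a power of $t$ whose exponent tends to $0$ as the integer $N$ of Section \ref{s4} tends to infinity.
\end{itemize}

\section{Preliminaries}\label{s2}

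\subsection{Some identities and a Volterra equation}

Put $\kappa=r^{-2}$, $e_1=D_1X_0$ and $e_2=D_2X_0$. Then $D_1\nu=-\kappa e_1$ and $D_2\nu=\kappa e_2$. Hence the Lorentzian area density of the moving graph $\tilde\xi(t)+X_0+\phi\nu$, relative to $dt\,dA$, is
\begin{equation}\label{Lag}
\cL=(1-\kappa^2\phi^2)\sqrt{1-p_0^2+p_1^2+p_2^2},
\end{equation}
where $p_1=D_1\phi/(1-\kappa\phi)$, $p_2=D_2\phi/(1+\kappa\phi)$ and $p_0=\p_t\phi+\dot{\tilde\xi}\cdot(\nu-p_1e_1-p_2e_2)$. For $\tilde\xi=0$ the equation is $\p_t^2\phi+H\phi=O(|\phi|_2^2)$. For a graph $z(t,x)$ it is
\begin{equation}\label{BI}
\Box z=\cN(z):=-\frac{Q_0(z,Q_0(z,z))}{2(1-Q_0(z,z))},\qquad Q_0(u,v)=\p_tu\,\p_tv-\nabla u\cdot\nabla v .
\end{equation}
Recall that $|Q_0(u,v)|\ls|\bar\p u||\p v|+|\p u||\bar\p v|$. A direct computation gives, for vector valued $\mathbf d(y)$,
\begin{equation}\label{darboux}
H(\mathbf d\cdot\omega)=-\mathbf w'\cdot\omega,\qquad\mathbf w=r^{-1}(r\mathbf d)' .
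\end{equation}

Suppose that a surface is $C^3$ close to a translate of $\cC$ near the waist. Its points with horizontal normal then form a closed curve, whose projection bounds a convex region. Let $\xi$ be the centroid of this region and $\pi\varrho^2$ its area. Let $h$ be the mean height of the curve, with respect to the area swept out from $\xi$. These quantities transform naturally under affine maps that preserve the horizontal and vertical directions. For the graph $X_0+\varphi\nu$ the curve is $y=-\p_y\varphi$ to first order. So, up to terms quadratic in $\varphi$,
\begin{equation}\label{waist}
\xi=\frac1\pi\int\varphi\,\omega\,d\theta,\qquad\varrho-1=\frac1{2\pi}\int\varphi\,d\theta,\qquad h=-\frac1{2\pi}\int\p_y\varphi\,d\theta\qquad(y=0).
\end{equation}

\begin{lemma}\label{lem:Vol}
{\bf (Inversion of a logarithmic kernel)}
Fix $c>0$, and let $\mathcal V_cu(t)=u(t)+\int_0^\infty s^{-1}(1-e^{-cs})u(t-s)\,ds$. Suppose that $u=0$ for $t\le t_0$, where $t_0\ge10$, and that $|\mathcal V_cu|\le\beta$ on $[t_0,T)$. Then on this interval
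\[
|u|\ls\beta,\qquad\Big|\int_{t_0}^tu\Big|\ls\frac1{\log t},
\]
uniformly in $t_0$ and $T$. If $T=\infty$, then $\log t\int_{t_0}^tu$ converges as $t\to\infty$.
\end{lemma}
\begin{proof}
The Laplace symbol of $\mathcal V_c$ is $m(p)=1+\log(1+c/p)$. The function $1/m$ is holomorphic off $[-c,0]$, except for a simple pole at $p_0=-ec/(e-1)$. It tends to $1$ at infinity and to $0$ at $p=0$. Deforming the contour, we find that $\mathcal V_c^{-1}$ is convolution with $\delta_0+K$, where
\[
K(t)=c'e^{p_0t}-\int_0^c\frac{e^{-xt}\,dx}{(1+\log(c/x-1))^2+\pi^2},\qquad 1+\int_0^\infty K=0 .
\]
Thus $|K(t)|\ls\beta(2+t)$ and $K_1(t):=1+\int_0^tK=(1+o(1))/\log t$. With $f=\mathcal V_cu$ we have $u=f+K*f$ and $\int_{t_0}^tu=K_1*f$. Splitting these integrals at $t/2$ gives the bounds. It also gives $\log t\,(K_1*f)\to\int f$, by dominated convergence.
\end{proof}

\subsection{Pointwise estimates in the plane}

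Let $\cK_j=\w t^{-1/2}\w{t-|x|}^{-1/2-j}\mathbf 1_{\{|x|\le t+C\}}$. For $F$ supported in the unit ball of $\R^{1+2}$, the classical decay estimates \cite[Section 6.2]{Ho} state that
\[
|E*F|\ls\cK_0\|F\|_{C^4},\qquad|\p E*F|\ls\cK_1\|F\|_{C^4},\qquad|\bar\p E*F|\ls\w t^{-1}\cK_0\|F\|_{C^4}.
\]
By a partition of unity, for general $F$,
\begin{equation}\label{ker}
|E*F|_*\ls\cK_0*|F|_*,\qquad|\p E*F|_*\ls\cK_1*|F|_*,\qquad\text{and}\quad\int\cK_1(t,x)\,dt\ls\w x^{-1/2}.
\end{equation}
A source known only up to some spacelike plane is extended across it with the same bounds. By causality this does not affect the solution below the plane.

The next lemma estimates $\p\Psi$, which solves the divergence form equation $\Box\p\Psi=\p F$. It replaces the corresponding estimates of \cite{HYY} when the center moves and no rotation field is available.

\begin{lemma}\label{lem:far}
{\bf (Spacetime decay of the gradient)}
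Let $|\dot\xi|\le1/20$, $|\xi(t)|\le t/20$ and $0<\alpha\le1/10$. Let $F$ be supported in $\{U\ge10\}$, with
\begin{equation}\label{src}
|F|_*\le t^{-1+\alpha}\rho^{-1}\min(\rho,U)^{-1}.
\end{equation}
Then $\Psi=E*F$ satisfies
\begin{align}
|\p\Psi|_*&\ls\rho^{-1/2}U^{-1+\alpha}\log U,\label{far1}\\
|\bar\p\Psi|&\ls t^{-1}U^{-1/2+\alpha}\log U\qquad(|x|\ge t/4).\label{far2}
\end{align}
If $|x|\le t/2$, $1\le\Lambda\le t$, and $F$ vanishes after time $t-\Lambda$, then $\rho$ may be replaced by $\Lambda$ in \eqref{far1}.
\end{lemma}
\begin{proof}
Let $(s,\tilde x)$ be a source point and $j=t-s-|x-\tilde x|$. On the support of the kernel, $-C\le j\le U$. The angle between $x$ and $x-\tilde x$ has cosine at least
\[
1-\frac{|x-\tilde x|-|x|+|\tilde x|}{|x-\tilde x|}\ge1-\frac{CU}{|x-\tilde x|}.
\]
Therefore $\bar\p\Psi$ is bounded with the kernel $(U/\w{t-s})^{1/2}\cK_1$.

\emph{Sources with $|\tilde x|\le s/2$.} These have $s\ls U$. If $s\le U/4$, then $\cK_1\ls t^{-1/2}U^{-3/2}$, and the total mass is $O(U^\alpha\log U)$. If $s\ge U/4$, write $\tilde x=\xi(s)+x'$. The source is $O(U^{-1+\alpha}\w{x'}^{-2})$. For fixed $x'$ we have $dj/ds\approx-1$, so $\int\cK_1ds\ls\w{x-\xi(t)-x'}^{-1/2}$. This integral is also $O(\Lambda^{-1/2})$ when $t-s\ge\Lambda$. Integration over $|x'|\ls U$ gives \eqref{far1} and the last assertion. It gives \eqref{far2} as well, because $t-s\approx t$ unless $U\approx t$.

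\emph{Sources with $|\tilde x|\ge s/2$.} They are bounded by a multiple of $G=s^{-2+\alpha}(s-|\tilde x|)^{-1}$. Let $\cK'=\w{t-s}^{-1}\w j^{-3/2}$ on the support of $\cK_1$. The two kernels are at most $Ct^{1/2}\cK'$ and $CU^{1/2}\cK'$. So it suffices to prove
\begin{equation}\label{far3}
\cK'*G\ls t^{-1}U^{-1+\alpha}\log U .
\end{equation}
Fix $j$, and put $u_0,v_0=t-j\mp|x|$ and $u_1,v_1=s\mp|\tilde x|$. Integration in the polar angle of $\tilde x$ gives
\[
\int\frac{\delta(t-j-s-|x-\tilde x|)}{|x-\tilde x|}\,G\,ds\,d\tilde x
=2\iint\frac{|\tilde x|\,G\,du_1dv_1}{\sqrt{(u_0-u_1)(v_0-v_1)(v_1-u_0)(v_0-u_1)}},
\]
where $1\le u_1\le u_0\le v_1\le v_0$. Here $v_0-u_1\approx v_0$ and $|\tilde x|G\ls v_1^{-1+\alpha}u_1^{-1}$. The $u_1$ integral is $O(u_0^{-1/2}\log(2+u_0))$, and the $v_1$ integral is $O(v_0^{-1/2}u_0^{-1/2+\alpha})$. The total is $O(v_0^{-1}u_0^{-1+\alpha}\log(2+u_0))$. Integrating against $\w j^{-3/2}$ gives \eqref{far3} for the range $j\le U/2$, and for all $j$ if $|x|\ge t/4$. In the remaining case $\cK'\ls t^{-5/2}$, and $G$ has mass $O(t^\alpha\log t)$.
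\end{proof}

We now introduce the profiles. For $\wp=(\xi,\ell,\lambda)$, let $\gamma=(1-|\ell|^2)^{-1/2}$ and $q=\lambda/\gamma$. Let $A_\ell$ be the map of $\R^2$ that stretches the direction of $\ell$ by $\gamma$. Fix a radial $\vartheta\in C_0^\infty(\{|x|<1\})$ with integral one, and set
\begin{gather*}
\bar z_\wp=\lambda\ach\big(|A_\ell(x-\xi)|/\lambda\big),\qquad Z_\wp=\vartheta*\big(\lambda\log|A_\ell(\cdot-\xi)|\big),\\
b_\wp=\bar z_\wp-Z_\wp-\lambda\log(2/\lambda),\qquad f_\wp=-2\pi q\,\vartheta(x-\xi).
\end{gather*}
For $|x-\xi|\ge3/2$ we have $\nabla^jb_\wp=O(|x-\xi|^{-2-j})$, and the same holds for derivatives in $(\ell,\lambda)$. The subscript $0$ refers to $\wp=(0,0,1)$.

Let $\wp(t)=(\xi(t),\ell(t),\lambda(t))$ with $\ell=\dot\xi$. Assume that $\wp(t)=(0,0,1)$ for $t\le t_0$, where $t_0$ is large, and that
\begin{equation}\label{par}
|\ddot\xi|+|\dot\lambda|\le\ve_1\beta(t),\qquad|\dot\xi|+|\lambda-1|\le\ve_1/\log t\qquad(t\ge t_0),
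\end{equation}
with $\ve_1$ small. For any profile $F_\wp$, let $F_{[t]}(s,x)=F_{\wp(t)}(x-(s-t)\ell(t))$ be its uniformly moving version. Derivatives of $F_{[t]}$ are taken in $(s,x)$, and are evaluated at $s=t$ unless stated otherwise. Then $\bar z_{[t]}$ solves \eqref{BI}, and $\Box Z_{[t]}=f_{[t]}$. Define
\[
f(t,x)=f_{\wp(t)}(x),\qquad Z=Z_0+E*(f-f_0),\qquad\cE=(\cE^0,\cE')=\p Z-\p Z_{[t]} .
\]

\begin{lemma}\label{lem:LW}
{\bf (Field of the moving charge)}
Under \eqref{par}, we have
\begin{gather}
|\cE|\ls\frac{\ve_1}{t\log t}\qquad(|x|\le t/2),\label{LW1}\\
|\p(Z-Z_0)|_*\ls\frac{\ve_1}{(tU)^{1/2}\log U},\qquad|\bar\p(Z-Z_0)|\ls\frac{\ve_1}t\qquad(|x|\ge t/4,\ U\ge t_0/2).\label{LW2}
\end{gather}
\end{lemma}
\begin{proof}
We treat a point charge and then convolve with $\vartheta$. In \eqref{LW2}, further spatial derivatives fall on $\vartheta$, and $\p_t^2=\Delta$ on this region. Put
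\[
u=t-s,\qquad\mathbf n=\frac{x-\xi(s)}u,\qquad\varsigma=u\sqrt{1-|\mathbf n|^2},\qquad m(\mathbf n,\ell)=\frac{(1,-\mathbf n)}{1-\mathbf n\cdot\ell}.
\]
Let $s_*\approx U$ be the retarded time, at which $\varsigma=0$. Then $\varsigma^2\approx(s_*-s)u$ and $\p\varsigma=-m\,\p_s\varsigma$. The field is $-\int q\varsigma^{-1}ds$ up to a constant, so its gradient is
\[
-\int_{-\infty}^{s_*}\Big[\frac qu(\mathbf n-\ell)\cdot\p_{\mathbf n}m+\big(\dot q\,m+q\,\dot\ell\cdot\p_\ell m\big)\Big]\frac{ds}\varsigma .
\]
We call the two terms the velocity term and the acceleration term.

In the velocity term use $\varsigma$ as the variable, so that $|ds|/\varsigma=d\varsigma/(u(1-\mathbf n\cdot\ell))$. The integrand becomes a smooth function of $q(s)$, $\ell(s)$ and $(x-\xi(s)-u\ell(s),\varsigma)$, homogeneous of degree $-2$ in the last group. The same function gives the field of a uniformly moving reference charge $(\xi^{\rm r},\ell^{\rm r},q^{\rm r})$. The difference is therefore bounded by
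\[
C\int o(s)\frac{ds}{u\varsigma},\qquad o(s)=|q(s)-q^{\rm r}|+|\ell(s)-\ell^{\rm r}|+u^{-1}|\xi(s)-\xi^{\rm r}(s)| .
\]
For \eqref{LW1} the reference is the tangent motion at time $t$. Then $o\ls\ve_1\beta(t)u$ for $s\ge t/20$, while $o\ls\ve_1/\log t+\ve_1\mathbf 1_{\{s\ge t_0\}}/\log s$ for earlier $s$. This gives $O(\ve_1\beta\log(2+t/|x-\xi(t)|)+\ve_1/(t\log t))$, which is acceptable after convolution with $\vartheta$. For \eqref{LW2} the reference is the static charge. Only $s\ge t_0$ contributes, and we get $O(\ve_1t^{-3/2}U^{1/2}/\log U)$.

In the acceleration term, the range $s\ge s_*/4$ contributes $O(\ve_1\beta(U)\int_{s_*/4}^{s_*}ds/\varsigma)$, which obeys the same bounds as required in \eqref{LW1} and the first part of \eqref{LW2}. For $t_0\le s\le s_*/4$ we have $\varsigma\approx(tU)^{1/2}$ and $|\p_s\varsigma|\ls\varsigma/U$. There the bracket equals
\[
\frac d{ds}\big[q\,m(\mathbf n,\ell)-m(\mathbf n,0)\big]+O\Big(\frac{\ve_1}{u\log s}\Big).
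\]
Integration by parts gives $O(\ve_1(tU)^{-1/2}/\log U)$. Finally, the acceleration term is parallel to $(1,-\mathbf n)$, and $|\mathbf n-x/|x||\ls U/t$ when $|x|\ge t/4$ and $s\ge t_0$. So its contribution to the good derivative is $O(\ve_1(U/t)(tU)^{-1/2})$.
\end{proof}

For $R=t^\sigma$ with $\sigma$ small, set
\[
k_R(u)=\frac{\mathbf 1_{\{u>R\}}}{\sqrt{u^2-R^2}},\qquad\Err=\ve_1^2\beta(t)+\ve_1t^{-1}R^{-1/3}.
\]
Let $\w{\cdot}_R$ denote the mean in $\theta$ over the ellipse $x=\xi(t)+\lambda A_\ell^{-1}R\omega$.

\begin{lemma}\label{lem:self}
{\bf (Mean of the field near the charge)}
Assume \eqref{par}, and that $\ddot\xi$ and $\dot\lambda$ have time derivatives $O_*(\ve_1t^{-1}R^{-20})$ on $[t/2,t]$. Then
\[
\w{\cE^0}_R=-\int k_R(u)\dot\lambda(t-u)\,du+O(\Err),\qquad\w{\cE'}_R=\frac12\int k_R(u)\ddot\xi(t-u)\,du+O(\Err).
\]
\end{lemma}
\begin{proof}
We have $\cE=\p E*(f-f_{[t]})$. Put $\delta\lambda(s)=\lambda(s)-\lambda(t)$ and $\delta\xi(s)=\xi(s)-\xi(t)-(s-t)\ell(t)$. We compare $\cE$ with the gradient $\cE^{\rm lin}$, at the point $R\omega$, of the field of the source
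\[
-2\pi\big(\delta\lambda(s)\,\delta_0(x)-\delta\xi(s)\cdot\nabla\delta_0(x)\big).
\]
Since $2\pi E(u,R\omega)=k_R(u)$, the circle mean of the time component of $\cE^{\rm lin}$ is $-k_R*\dot\lambda$. The circle mean of the spatial component is $\frac12\Delta(k_R*\delta\xi)=\frac12k_R*\ddot\xi$. It remains to show that $\cE-\cE^{\rm lin}=O(\Err)$. We split both sources with the cutoff $\chi_{[10,20]}(u/R)$, where $u=t-s$.

In the recent part we may replace $q(s)-q(t)$ by $-u\dot q(t)$ and $\delta\xi$ by $\frac12u^2\ddot\xi(t)$, and linearize in $\delta\xi$. The error is $O(\ve_1t^{-1}R^{-10})$. By scaling, a point charge then gives $\mathbf R(\ell(t),(x-\xi(t))/R)\cdot(\dot q,q\ddot\xi)$ with $\mathbf R$ smooth. The linear source gives $\mathbf R(0,\omega)\cdot(\dot\lambda,\ddot\xi)$. Taking into account the convolution with $\vartheta$, the difference is $O(\ve_1^2\beta+\ve_1\beta/R)$.

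In the old part the kernel is smooth, with $\p^jE=O(u^{-1-j})$. Write $\xi(t)-\xi(s)=u\bar\ell$. By Taylor's formula the difference is at most
\[
C\int_{u\ge R}\frac{o}{u^2}\Big(o+\frac{\ve_1}{\log t}+\frac1R\Big)du,\qquad o=|\bar\ell-\ell(t)|+|\ell(s)-\ell(t)|+|\delta\lambda(s)| .
\]
For $u\le t/2$ we have $o\ls\ve_1\beta(t)u$. For $u\ge t/2$ we have $o\ls\ve_1/\log t+\ve_1\mathbf 1_{\{s\ge t_0\}}/\log s$. The integral is thus $O(\ve_1^2\beta+\ve_1t^{-1}R^{-1})$.
\end{proof}

\section{Some estimates for the linearized equation}\label{s3}

In this section the time variable is called $\tau$.

\begin{lemma}\label{lem:LE}
{\bf (Local energy of high time derivatives)}
There is an absolute integer $n_0$ such that the following holds. Let $G$ be compactly supported in $\R\times\cC$, and let $v$ be the forward solution of $(\p_\tau^2+H)v=G$. Then for some constant $c$,
\[
\|r^{-3/2}(\p_\tau^{n_0}v-ce^{\mu\tau}\varphi_\mu)\|_{L^2(\R\times\cC)}\ls\sum_{i\le n_0+1}\|r^{3/4}\p_\tau^iG\|_{L^2(\R\times\cC)} .
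\]
\end{lemma}
\begin{proof}
On the angular mode $m$, conjugation by $r^{1/2}$ turns $H$ into $-\p_y^2+V$, with $V=(m^2-\frac14)r^{-2}-\frac54r^{-4}$. Let $k\ne0$ be real, and let $u$ be the outgoing solution of $-u''+(V-k^2)u=F$. We claim that, uniformly in $m$,
\begin{equation}\label{LAP}
\|r^{-3/2}u\|_{L^2(dy)}\ls(|k|+|k|^{-n_0})\|r^{3/4}F\|_{L^2(dy)} .
\end{equation}

Let $|m|\le1$. For a homogeneous solution, $Q=|u'|^2+(k^2+r^{-2})|u|^2$ satisfies $|Q'|\ls r^{-2}(k^2+r^{-2})^{-1/2}Q$. The coefficient has integral $O(\log(2+|k|^{-1}))$. So the Jost solutions are $O(\w{1/k}^C)$ on the whole line. Their Wronskian has modulus at least $2|k|$, by conservation of flux. Hence the Green function is $O(|k|^{-1}\w{1/k}^C)$, which gives \eqref{LAP}.

Let $|m|\ge2$. Set $Q=|u'|^2+(k^2-V)|u|^2$ and $B=\int|F|(|u'|+|ku|+r^{-3}|u|)$. The imaginary part of $\int F\bar u$ gives $Q(\pm\infty)\le2B$. With $a=y/r$,
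\[
\big(aQ+a'\,\mathrm{Re}(u'\bar u)-\tfrac12a''|u|^2\big)'=2a'|u'|^2-\big(aV'+\tfrac12a'''\big)|u|^2-\mathrm{Re}\,F(2a\bar u'+a'\bar u).
\]
Here $a'=r^{-3}$, and
\[
-aV'-\tfrac12a'''=r^{-7}\big[\tfrac32-\tfrac72y^2+\tfrac{15}2y^4+2(m^2-4)y^2r^2\big]\gtrsim r^{-3}+m^2y^2r^{-5}.
\]
Therefore $\int r^{-3}(|u'|^2+|u|^2)+m^2y^2r^{-5}|u|^2\ls B$. Since $Q'=-V'|u|^2-2\mathrm{Re}\,F\bar u'$, it follows that $|Q|\ls B$ for $|y|\ge1$. Together these bounds give $\int r^{-3/2}(|u'|^2+|ku|^2)\ls\w k^2B$. By Cauchy--Schwarz, $B^{1/2}\ls\w k\|r^{3/4}F\|$, and \eqref{LAP} follows.

Choose $c'$ so that the $\varphi_\mu$ component of $v-c'e^{\mu\tau}\varphi_\mu$ decays as $\tau\to\pm\infty$. This function is tempered in $\tau$. On each angular mode, its Fourier transform for $k\ne0$ is the outgoing solution with source $\hat G(k)$. By \eqref{LAP} and Plancherel's theorem, its $n_0$-th time derivative is the sum of a function obeying the asserted bound and a polynomial in $\tau$. The polynomial vanishes, because $v=0$ for very negative $\tau$.
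\end{proof}

Fix $\ell\in\R^2$ with $|\ell|\le1/20$, and put
\[
\cD(\Lambda)=\{-\Lambda\le\tau\le-\ell\cdot r\omega,\ r\le\Lambda\},\qquad\zeta_\Lambda=\chi_{[-2,-1]}(\tau/\Lambda).
\]
On each end of $\cC$ we use $r\omega\in\R^2$ as coordinate. For $r\ge2$, $H+\Delta$ is then a second order operator whose coefficients are independent of $\tau$ and are $O_*(r^{-2})$. For a function $V$ on $\R^{1+2}$ define
\begin{equation}\label{T}
\cT_\Lambda V=E*([\Box,\zeta_\Lambda]V)=\zeta_\Lambda V-E*(\zeta_\Lambda\Box V).
\end{equation}
This is the free wave determined by $V$ at times $\tau\approx-\Lambda$. Its smallness near the origin expresses that little radiation comes in.

\begin{lemma}\label{lem:slow}
{\bf (Slow variation near the neck)}
Let $L$ be large. Let $v$ be given on $\cD(4L^4)$, and let $V_\pm=\chi_{[2,3]}(r)v$ on the two ends. Suppose that
\[
|v|_*\le1,\quad|(\p_\tau^2+H)v|_*\le L^{-12}\ \text{ on }\cD(4L^4),\qquad|\cT_{L^4}V_\pm|_*\le L^{-1}\ \text{ on }\cD(L^2).
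\]
Then for some $c=O(1)$,
\[
\|r^{-3/2}(\p_\tau^{n_0+2}v-ce^{\mu\tau}\varphi_\mu)\|_{L^2(\cD(L))}\ls L^{-1/5}.
\]
\end{lemma}
\begin{proof}
Let $V$ be either of $V_\pm$, and let $F=\zeta_{L^4}\Box V$ and $e=\cT_{L^4}V$. Then $F=O_*(\w r^{-2})$, and $V=E*F+e$ on $\cD(L^2)$. By \eqref{ker}, $\p_\tau V=O_*(\w r^{-1/2}\log L)$ on $\cD(L^2)$. Using the equation again, $F'=\p_\tau F$ is $O_*(\w r^{-5/2}\log L)$ there. Elsewhere it is $O_*(\w r^{-2})$.

Put $\zeta=\zeta_L$ and $\tilde e=\cT_L\p_\tau V$. On $\cD(10L)$ we have $\p_\tau V=E*F'+\p_\tau e$, hence
\[
\p_\tau\tilde e=(\p_\tau\zeta)\p_\tau V+\zeta\p_\tau^2e+\big[\zeta\,(\p_\tau E*F')-\p_\tau E*(\zeta F')\big].
\]
The commutator in brackets is bounded with the kernel $\cK_1(u,x)\min(1,\w u/L)$. The integral of this kernel in $u$ is $O(L^{-1}\w x^{1/2}\log L)$. Sources outside $\cD(L^2)$ have $u\gtrsim L^2$, and for them the integral is $O(L^{-1})$. Integrating in space, we get
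\begin{equation}\label{etilde}
\p_\tau\tilde e=O_*(L^{-1}\w r^{1/2}\log^3L)\qquad\text{on }\cD(10L).
\end{equation}

Let $\chi=\chi_{[3,4]}(r)$, and define on $\cC$
\[
\tilde v=\p_\tau\Big(\zeta\p_\tau v-\sum_\pm\chi\tilde e_\pm\Big).
\]
This function vanishes for $\tau\le-2L$. Since $\chi\Box\tilde e_\pm=\chi[\p_\tau^2,\zeta]\p_\tau v$ on each end, the commutators with $\zeta$ cancel for $r\ge4$. For $r\le4$ they are $O_*(L^{-1})$. By \eqref{etilde},
\[
G:=(\p_\tau^2+H)\tilde v=O_*(L^{-1}r^{-3/2}\log^3L)\qquad\text{on }\cD(10L).
\]
Extend $G$ from $\cD(5L)$, with the same bound, to a function supported in $\{|\tau|\le6L,\ r\le6L\}$ and vanishing for $\tau\le-2L$. By finite speed of propagation, the forward solution agrees with $\tilde v$ on $\cD(L)$. We have $\|r^{3/4}\p_\tau^iG\|_{L^2}\ls L^{-1/4}\log^3L$. On $\cD(L)$, $\tilde v-\p_\tau^2v$ is bounded by \eqref{etilde}. Lemma \ref{lem:LE} now gives the estimate. Restricting it to a unit region shows that $c=O(1)$.
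\end{proof}

\section{Bootstrap assumptions and estimates away from the neck}\label{s4}

\subsection{Bootstrap assumptions}

We fix the constants in the following order. First
\[
n=n_0+4,\qquad\sigma=\frac1{10^5n},\qquad\eta=\frac\sigma{100}.
\]
Then we take $N$ so large that all exponents $0+$ below are less than $\eta/100$, and set $N_0=N+10$. Then we take $t_0$ large, and finally $\ve$ small. Implicit constants may depend on $N$ and $R_0$, but not on $t_0$ or $\ve$. Put
\[
\ve_1=t_0^2\ve,\qquad R=t^\sigma,\qquad\fh(t)=\ve_1t^{-1-1/2000}.
\]

Let $|\fa|\ls\ve$, and prescribe the data at time $t_0$. We use the standard local theory for quasilinear wave equations \cite[Section 6.4]{Ho} and finite speed of propagation. Multiply the normal graph function of the solution by $\chi_{[t_0,t_0+1]}(t)$, and extend it by zero. The resulting surfaces $\cS_t$ equal $\cC$ for $t\le t_0$, and also for $|x|\ge t-t_0+C$. They solve the equation except for a forcing term $O_*(\ve_1t_0^{-2})$, supported in $t_0\le t\le t_0+1$ and in a bounded region of space.

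Let $\xi(t),\varrho(t),h(t)$ be the quantities of \eqref{waist} for $\cS_t$. Set $\ell=\dot\xi$, $\lambda=\gamma^{1/2}\varrho$ and $\wp=(\xi,\ell,\lambda)$. We describe $\cS_t$ in three ways.

(i) Let $\tilde\xi$ be the convolution of $\xi$ with a fixed smooth probability density supported in $[0,1]$. Write $\cS_t=\{\tilde\xi(t)+X_0+\phi\nu\}$, and put $\cU=(\kappa\phi,D\phi)$.

(ii) Let $\sd(t,y,\theta)$, for $r\le t^{1/2}$, be the normal graph function over $\cC$ of the image of $\cS_t$ under
\[
Y=\lambda^{-1}\big(A_\ell(x-\xi),\,z-h\big).
\]
This image has centroid $0$, height $0$ and radius $1$. So the three integrals in \eqref{waist}, taken for $\sd$, are quadratic in $\sd$.

(iii) For $|x-\xi|\ge3/2$, $\cS_t$ consists of two graphs $z_\pm(t,x)$. Put
\[
b=b_{\wp(t)}+\chi_{[1/4,1/2]}(|x|/t)(b_0-b_{\wp(t)}),\qquad\psi_\pm=z_\pm\mp(Z+b+\log2).
\]
Let $c_\pm(t)$ be the mean of $\psi_\pm$ over $|x-\xi|=3$. The good unknowns are
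\[
\Psi_\pm=c_\pm+\chi_{[2,3]}(|x-\xi|)(\psi_\pm-c_\pm).
\]
They are smooth on $\R^2$, and vanish for $t\le t_0$ and for $U\le t_0/2$.

Descriptions (ii) and (iii) are related by
\begin{equation}\label{zd}
z_\pm-h\mp\bar z_{\wp(t)}=\mp\lambda\frac r{|y|}\sd+O_*(|\sd|_*^2),\qquad r\omega=\lambda^{-1}A_\ell(x-\xi),\quad\pm y>0.
\end{equation}

Let $I_t=[t-1,t]\times\{r\le3t\}$. On $[t_0,T]$ we assume \eqref{par} and
\begin{gather}
|\cU|_3\le\ve_1,\qquad\|\cU\|_{H^N(I_t)}\le\ve_1t^2,\qquad|\dot h|\le\ve_1\beta,\label{B1}\\
|\sd|\le\ve_1t^{-1+\eta}\qquad(r\le10),\label{B2}\\
|\p\Psi_\pm|\le\ve_1\rho^{-1/2}U^{-1+\eta},\qquad|\bar\p\Psi_\pm|\le\ve_1t^{-1}\quad(|x|\ge t/4),\label{B3}\\
|\varrho^{(n)}(t)|\le\fh(t).\label{B4}
\end{gather}

\begin{proposition}\label{prop}
Under these assumptions, \eqref{par} and \eqref{B1}--\eqref{B3} hold with $\ve_1/2$ in place of $\ve_1$. Moreover,
\begin{equation}\label{unst}
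\Big|\varrho^{(n+1)}-\frac\mu{\gamma\lambda}\varrho^{(n)}\Big|\ls\ve_1t^{-1-1/1500}.
\end{equation}
\end{proposition}

The assumptions are in force until the end of Subsection \ref{s62}.

\subsection{Interpolation and first estimates}

\begin{lemma}\label{lem:int}
{\bf (Recovery of derivatives)}
Let $F$ be one of $\xi,\lambda-1,\varrho-1,h,\sd,\cE,\Psi_\pm$, $\bar\p\Psi_\pm$, $\bar\p(Z-Z_0)$, or the function $\varphi$ of Section \ref{s5}, or a derivative of one of these. If $F$ has $L^2$ norm at most $\ve_1w$ on a spacetime unit ball, where $w\ge t^{-2}$, then $|F|_*\ls\ve_1t^{0+}w$ there. The balls are intersected with $\{t\le T\}$, and good derivatives are considered only for $|x|\ge t/5$.
\end{lemma}
\begin{proof}
Let $M=\lfloor N^{1/3}\rfloor$. By \eqref{B1} and the Gagliardo--Nirenberg inequality, $|\cU|_M\ls\ve_1t^{2(M+2)/N}$. For $r\ge2t$ this is clear, since $\phi$ then describes $\cC-\tilde\xi$. The surfaces in (i)--(iii) are related by implicit function theorems, which apply uniformly by the first bound in \eqref{B1}. The chain rule produces products of at most $M$ derivatives of $\cU$, and $Z-Z_0$ is bounded by \eqref{ker}. Each $F$ vanishes for the static catenoid. Hence $|F|_{M-C}\ls\ve_1t^C$, with $C$ independent of $N$. Interpolating once more proves the lemma.
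\end{proof}

For $|x|\le t/2$ and $|x-\xi|\ge2$, put
\[
\mathsf M=\sum_\pm\sum_{j=1}^2|\p^jz_\pm\mp\p^j\bar z_{[t]}|_* .
\]
For $|x-\xi|\le2$, let $\mathsf M$ be the supremum of this quantity over $2\le|x-\xi|\le3$.

\begin{lemma}\label{lem:source}
{\bf (Source of the good unknowns)}
We have
\begin{gather}
\mathsf M\ls\ve_1t^{-1}t^{0+}(1+t^\eta\rho^{-1/2}),\qquad|\sd|_*\ls\ve_1t^{-1+2\eta}r,\label{M}\\
|\Box\Psi_\pm|_*\ls
\begin{cases}t^{0+}\rho^{-2}(\mathsf M+\ve_1t^{-1}),&|x|\le t/2,\\
\ve_1t^{0+}t^{-2}U^{-1},&|x|\ge t/2.\end{cases}\label{boxPsi}
\end{gather}
In particular, $\ve_1^{-1}\Box\Psi_\pm$ obeys \eqref{src}, up to a constant, with $\alpha=3\eta/2$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:int}, the functions $\ddot\xi,\dot\lambda,\dot h$ are $O_*(\ve_1t^{-1}t^{0+})$. So is $\cE$ on $|x|\le t/2$, by \eqref{LW1}. Also
\[
\p b-\p b_{[t]}=O_*(\ve_1t^{-1}t^{0+}\rho^{-2})\qquad(|x|\le t/2).
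\]
In the transition region $t/4\le|x|\le t/2$ this uses $\p(b_0-b_{[t]})=O_*(\ve_1t^{-3})$. For $|x-\xi|\ge3$,
\begin{equation}\label{dz}
\p z_\pm\mp\p\bar z_{[t]}=\pm\cE\pm(\p b-\p b_{[t]})+\p\Psi_\pm .
\end{equation}
Thus \eqref{B3} bounds $\mathsf M$ there. Closer to the neck we use \eqref{B2} and \eqref{zd}. Integrating the spatial gradient outward from the neck gives the bound for $\sd$.

Outside the support of $f$ we have $\Box Z=0$ and $\Box b_{[t]}=\cN(\bar z_{[t]})$. Since $\cN$ is odd,
\[
\pm\Box\psi_\pm=\big[\cN(\pm z_\pm)-\cN(\bar z_{[t]})\big]-\big[\Box b-\Box b_{[t]}\big],
\]
up to the initial forcing, which is harmless. The nonlinearity is cubic, and $\p\bar z_{[t]}=O_*(\rho^{-1})$. This gives the first line of \eqref{boxPsi}. The terms created by the cutoff in $\Psi_\pm$ involve only $\psi_\pm-c_\pm$ and derivatives of $\psi_\pm$ on $2\le|x-\xi|\le3$, and obey the same bound.

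For $|x|\ge t/2$ we compare with $\bar z_0$ instead, whose gradient is $O_*(t^{-1})$. By \eqref{LW2}, \eqref{B3} and Lemma \ref{lem:int}, the difference $z_\pm\mp\bar z_0$ has gradient $O_*(\ve_1t^{0+}(tU)^{-1/2})$. Its good derivatives are $O_*(\ve_1t^{0+}t^{-1})$. By \eqref{BI}, every term of $\cN$ contains a good derivative. This gives the second line.
\end{proof}

\section{Local decay estimates and modulation equations}\label{s5}

\subsection{Slow variation of the neck}

Fix $t_*\in[t_0,T]$. A star denotes values at $t_*$. Put $L=t_*^{1/200}$, $T_*=\p_t+\ell_*\cdot\nabla$, and
\[
Y_*=(Y_*',Y_*^3)=\lambda_*^{-1}\big(A_{\ell_*}(x-\xi_*-(t-t_*)\ell_*),\,z-h_*\big),\qquad\tau=\frac{t-t_*}{\gamma_*\lambda_*}-\ell_*\cdot Y_*' .
\]
The map $(t,x,z)\mapsto(\tau,Y_*)$ is a Poincar\'e transformation followed by a dilation, so it preserves the equation.

We work on the window $t_*-10L^4\le t\le t_*$, $r\le5L^4$. Let $\varphi(t,y,\theta)$ be the normal graph function of $Y_*(\cS_t)$ over $\cC$. By \eqref{par} and \eqref{M}, both $\varphi$ and $Y-Y_*$ are $O_*(\ve_1t^{-9/10})$. We call a term \emph{negligible} if it is $O_*(\ve_1t^{-3/2})$. Terms quadratic in these quantities are negligible, and so is the initial forcing.

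Let $\delta\xi=\xi-\xi_*-(t-t_*)\ell_*$, $\delta\lambda=\lambda-\lambda_*$, $\delta h=h-h_*$ and $\delta A=A_\ell-A_{\ell_*}$. Up to a negligible term, $\varphi-\sd$ equals $\nu\cdot(Y_*-Y)$. That is, $\varphi=\sd+\Pi+\text{negligible}$, where
\begin{equation}\label{Pi}
\Pi=\lambda_*^{-1}\big(A_{\ell_*}\delta\xi\cdot\nu'+\delta h\,\nu_3+\delta\lambda\,X_0\cdot\nu\big)-\omega\cdot(\delta A)A_{\ell_*}^{-1}\omega .
\end{equation}
Note that $X_0\cdot\nu=1-(y/r)\ash y$ and $\nabla_\ell A_\ell=O(|\ell|)$. Replacing $Y_*'$ by $r\omega$ in the definition of $\tau$ causes only negligible errors, and we do so. Then the window contains $\cD(4L^4)$, we have $\p_\tau=\gamma_*\lambda_*\p_t$ at fixed $(y,\theta)$, and
\begin{equation}\label{lin}
(\p_\tau^2+H)\varphi\ \text{ is negligible},
\end{equation}
where $H$ acts at fixed $\tau$.

\begin{lemma}\label{lem:fast}
{\bf (Improved decay of time derivatives)}
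The estimate \eqref{unst} holds, and
\begin{equation}\label{fast}
|\dddot\xi|_*+|\ddot\lambda|_*+|\ddot h|_*+|\p_t\sd|_*\ls\ve_1t^{-1}R^{-20}\qquad(r\le2R).
\end{equation}
\end{lemma}
\begin{proof}
Put $v=\p_\tau^2\varphi$ and $B=\ve_1t_*^{-1+2\eta}$. We check the hypotheses of Lemma \ref{lem:slow} for $v/(CB)$.

For $r\le10$, \eqref{B2} and \eqref{Pi} give $v=O_*(B)$. For $r\ge2$, the analogue of \eqref{zd} in the frame $Y_*$ gives
\[
v=\mp\gamma_*^2\lambda_*\frac{|y|}r\,T_*^2z_\pm+\text{negligible}.
\]
The function $T_*^2\bar z_{[t]}$ is quadratic in $\ell-\ell_*$. So $v=O_*(B)$ by \eqref{M}. In the same way $T_*^2Z=O_*(B)$ and $T_*^2b=O_*(B\rho^{-2})$, while $T_*^2\Psi_\pm=O_*(B)$ by \eqref{B3}. The second hypothesis follows from \eqref{lin}. Furthermore, on the part of $\R^{1+2}$ corresponding to $\cD(4L^4)$,
\[
V_\pm=-\gamma_*^2\lambda_*\,T_*^2(Z\pm\Psi_\pm)+O_*(B\rho^{-2}).
\]
Write $\cT=\cT_{L^4}$ and $\zeta=\zeta_{L^4}$. We estimate $\cT$ of each term on $\cD(L^2)$.

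For the last term, $[\Box,\zeta]$ gains a factor $L^{-4}$, and \eqref{ker} gives $O_*(BL^{-4}\log^2L)$.

For $\Psi=\Psi_\pm$ and $F=\Box\Psi$, \eqref{T} gives
\[
\cT T_*^2\Psi=E*\big((1-\zeta)T_*^2F\big)=T_*E*\big((1-\zeta)T_*F\big)+E*\big((T_*\zeta)T_*F\big).
\]
The first term is $O_*(BL^{-2})$, by Lemma \ref{lem:source} and the last assertion of Lemma \ref{lem:far} with $\Lambda\approx L^4$. The second is $O_*(BL^{-4}\log^2L)$, as before.

For $Z$ we use $T_*f_{[t_*]}=0$ to write $\cT T_*^2Z=E*((1-\zeta)T_*^2(f-f_{[t_*]}))$. On the support of this source the kernel is smooth, and we move both derivatives onto it. At time $t_*-u$ the charges differ by $O(\ve_1u/t_*)$ and the positions by $O(\ve_1u^2/t_*)$. The result is
\[
O_*\Big(\int_{cL^4}^\infty u^{-3}\,\frac{\ve_1u}{t_*}\,du\Big)=O_*(BL^{-4}).
\]

Thus Lemma \ref{lem:slow} applies, with $L^{-1/5}=t_*^{-1/1000}$ and some $c=O(B)$. The interpolation of Lemma \ref{lem:int} also applies to $\p_\tau^n\varphi-ce^{\mu\tau}\varphi_\mu$, since $e^{\mu\tau}\varphi_\mu$ has bounded derivatives on $\cD(L)$. We obtain
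\begin{equation}\label{high}
\p_\tau^n\varphi=ce^{\mu\tau}\varphi_\mu+O_*(\ve_1t^{-1-1/1500}r^{3/2})\qquad\text{on }\cD(L/2).
\end{equation}

By \eqref{waist}, the functions $\lambda_*^{-1}A_{\ell_*}\delta\xi$, $\varrho/\varrho_*-1$ and $\lambda_*^{-1}\delta h$ equal the three integrals for $\varphi$, up to negligible terms. Hence for $i=0,1$,
\[
\varrho^{(n+i)}(t_*)=c\,c_*\Big(\frac\mu{\gamma_*\lambda_*}\Big)^i+O(\ve_1t_*^{-1-1/1500}),
\]
with the same constant $c_*\approx1$. This proves \eqref{unst}, and \eqref{B4} gives $|c|\ls\fh(t_*)$. By \eqref{high}, the $n$-th derivatives of $\xi,\varrho,h$ at $t_*$ are $O_*(\fh)$. So is that of $\lambda=\gamma^{1/2}\varrho$. By \eqref{Pi}, $\p_t^n\sd=O_*(\fh r^2)$ for $r\le L/4$. These bounds hold at every time $t_*$.

Let $F$ be one of $\ddot\xi,\dot\lambda,\dot h,\sd(\cdot,y,\theta)$, where $r\le3R$. We know that $|F|\ls\ve_1t^{-1+2\eta}R^2$ and $|\p_t^nF|\ls\ve_1t^{-1-1/2500}R^2$. On the interval $[t-\Lambda,t]$,
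\[
|\p_tF|\ls\Lambda^{-1}\sup|F|+\Lambda^{n-1}\sup|\p_t^nF| .
\]
Take $\Lambda=t^{1/(2500n)}=R^{40}$. Lemma \ref{lem:int} then gives \eqref{fast}.
\end{proof}

\subsection{Improved local decay and modulation equations}

\begin{lemma}\label{lem:loc}
{\bf (Local decay of $\sd$)}
For $r\le R$,
\begin{equation}\label{ell}
H\sd=-\ddot\xi\cdot\nu'+O\Big(\frac{\ve_1^2\beta}{r\log t}+\ve_1t^{-1}R^{-10}\Big).
\end{equation}
For $r\le R/2$,
\begin{equation}\label{dloc}
|\sd|_*\ls\ve_1t^{-1}t^{0+}r^{3/2}.
\end{equation}
\end{lemma}
\begin{proof}
The function $l=\ell_*\cdot r\omega$ is harmonic on $\cC$. So in the variables $(t,y,\theta)$, \eqref{lin} says that
\[
(\gamma_*\lambda_*)^2(1-|\nabla l|^2)\p_t^2\varphi-2\gamma_*\lambda_*\nabla l\cdot\nabla\p_t\varphi+H\varphi
\]
is negligible. At $t=t_*$ we have $\varphi=\sd$. By \eqref{Pi} and \eqref{fast}, up to errors $O(\ve_1t^{-1}R^{-19})$ we have $\p_t^2\varphi=\lambda^{-1}A_\ell\ddot\xi\cdot\nu'$ and $\nabla\p_t\varphi=O(\ve_1\beta/r)$. Since $|\ell|+|\lambda-1|\le\ve_1/\log t$, this proves \eqref{ell}.

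In particular $|H\sd|\ls\ve_1/(tr)$. On $r=R$ we have $|\nabla\sd|\ls\ve_1/t$, by \eqref{zd}, \eqref{dz}, \eqref{LW1} and \eqref{B3}. The integrals \eqref{waist} of $\sd$ are negligible. We treat the angular modes separately. In the coordinate $s=\ash y$ we have $r=\cosh s$ and $r^2H=-\p_s^2-\p_\theta^2-2r^{-2}$.

The zero mode solves $u_{ss}+2r^{-2}u=O(\ve_1r/t)$ with negligible Cauchy data at $s=0$. Hence it is $O(\ve_1r/t)$.

For the first mode $\mathbf d\cdot\omega$ we use \eqref{darboux}. We have $|\mathbf w|\ls\ve_1/t$ at $r=R$, and $\int|\mathbf w'|\,dy\ls\ve_1/t$ by \eqref{ell}. As $\mathbf d(0)$ is negligible, $|\mathbf d|\ls\ve_1r/t$.

Let $u(s)$ be the $L^2(d\theta)$ norm of the remaining modes. It satisfies $-u_{ss}+2u\le C\ve_1r/t$ in the sense of distributions, and $u\ls\ve_1r/t$ at $r=R$. Since $(-\p_s^2+2)r=r$, the maximum principle gives $u\ls\ve_1r/t$.

Thus $\sd$ has $L^2$ norm $O(\ve_1r^{3/2}/t)$ on unit balls. Lemma \ref{lem:int} gives \eqref{dloc}.
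\end{proof}

\begin{lemma}\label{lem:mod}
{\bf (Modulation equations)}
There are absolute constants $c_0,c_1>0$ such that
\begin{equation}\label{mod}
|\mathcal V_{c_0}\ddot\xi|+|\mathcal V_{c_1}\dot\lambda|+|\dot h|\ls\Err .
\end{equation}
Consequently \eqref{par} and the bound for $\dot h$ in \eqref{B1} hold with $\ve_1/2$.
\end{lemma}
\begin{proof}
Let $\mathsf D=\frac12(z_+-z_-)-\bar z_{\wp(t)}$ and $\mathsf T=\p_t+\ell(t)\cdot\nabla$. We compute the derivatives of $\mathsf D$ in two ways, on the ellipse of Lemma \ref{lem:self}. It corresponds to $y=\pm y_R$, where $r=R$. On it, $|\p\Psi_\pm|\ls\Err$ by \eqref{B3}.

By \eqref{dz}, $\nabla\mathsf D=\cE'+O(\Err)$. On the other hand, \eqref{zd} and \eqref{M} give
\[
\w{\nabla\mathsf D}_R=-\tfrac14A_\ell\big(\mathbf w(y_R)-\mathbf w(-y_R)\big)+O(\Err),
\]
where $\mathbf w$ belongs to the first mode of $\sd$. Here we used that the circle mean of $\nabla(\mathbf d(r)\cdot\omega)$ is $\frac12(\p_r\mathbf d+\mathbf d/r)$. By \eqref{darboux} and \eqref{ell},
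\[
\mathbf w(y_R)-\mathbf w(-y_R)=2\ddot\xi\,\ash y_R+O(\Err)=2\ddot\xi\log(2R)+O(\Err).
\]
Lemma \ref{lem:self} applies by \eqref{fast}, and we obtain
\begin{equation}\label{mod1}
k_R*\ddot\xi+\log(2R)\,\ddot\xi=O(\Err).
\end{equation}

Next, $\mathsf T\mathsf D=O(\Err)$ by \eqref{zd} and \eqref{fast}. We have $\mathsf T\bar z_{[t]}=0$, and $\ell\cdot\cE'=O(\ve_1^2\beta)$ by \eqref{LW1}. So \eqref{dz} gives $\frac12\mathsf T(z_+-z_-)=\cE^0+O(\Err)$. Differentiating the parameters gives $\mathsf T(\bar z_{\wp(t)})=\dot\lambda(\log(2R)-1)+O(\Err)$. By Lemma \ref{lem:self},
\begin{equation}\label{mod2}
k_R*\dot\lambda+(\log(2R)-1)\dot\lambda=O(\Err).
\end{equation}
Similarly, $\mathsf T(\frac12(z_++z_-)-h)=O(\Err)$, and $z_++z_-=\Psi_++\Psi_-$ on the ellipse. Hence $\dot h=O(\Err)$.

For $j=0,1$, consider the measure
\[
\mathfrak m_j=(\log(2R)-j-1)\delta_0+\big(k_R(u)-u^{-1}(1-e^{-c_ju})\big)du .
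\]
Its total mass is $\log4-j-1-\log c_j-\gamma_{\rm E}$, where $\gamma_{\rm E}$ is Euler's constant. We choose $c_j$ to make this zero. Also $\int u\,d|\mathfrak m_j|\ls R$ and $|\mathfrak m_j|([t/2,\infty))\ls R^2t^{-2}$. By \eqref{fast}, $\mathfrak m_0*\ddot\xi$ and $\mathfrak m_1*\dot\lambda$ are $O(\Err)$. Thus \eqref{mod1} and \eqref{mod2} give \eqref{mod}.

Finally $\Err\ls(\ve_1^2+\ve_1t_0^{-\sigma/4})\beta$. The last assertion follows from Lemma \ref{lem:Vol}, for $t_0$ large and $\ve_1$ small.
\end{proof}

\section{Improved estimates and proofs of the theorems}\label{s6}

\subsection{Improved pointwise estimates}

\begin{lemma}\label{lem:pw}
{\bf (Improved bounds for $\Psi_\pm$ and $\phi$)}
The bounds \eqref{B2}, \eqref{B3} and $|\cU|_3\le\ve_1$ hold with $\ve_1/2$. Moreover,
\begin{gather}
|\p(z_\pm\mp\bar z_0)|_*\ls\frac{\ve_1}{(tU)^{1/2}\log U}\qquad(|x|\ge t/4,\ U\ge t_0/2),\label{wz}\\
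|h|\ls\ve_1t^{-1/2+\eta},\qquad|\lambda-1|\ls\frac{\ve_1}{\log^2t},\qquad|\phi|+|D\phi|_3\ls\frac{\ve_1}{\log t}.\label{sup}
\end{gather}
\end{lemma}
\begin{proof}
The estimate \eqref{dloc} improves \eqref{B2}. For $\rho\le t^{\eta/2}$ we bound $\mathsf M$ by \eqref{dloc} and \eqref{zd}. For larger $\rho$ we use \eqref{M}. In both cases $\mathsf M\ls\ve_1t^{0+}t^{-1+3\eta/4}$. By \eqref{boxPsi}, Lemma \ref{lem:far} applies with $\alpha=4\eta/5$. Since $U\ge t_0/2$ on the support of $\Psi_\pm$, it improves \eqref{B3} when $t_0$ is large. Together with \eqref{LW2}, it gives \eqref{wz}.

Integrating \eqref{B3} inward along rays gives $|\Psi_\pm|\ls\ve_1t^{-1/2+\eta}$. Comparing $z_++z_-=\Psi_++\Psi_-$ with \eqref{zd} at $|x-\xi|=3$, we get the bound for $h$.

Integrating \eqref{wz} inward gives $z_\pm\mp\bar z_0=O(\ve_1/\log t)$ for $|x|\ge t/4$. Integrating \eqref{dz} outward from the neck gives $z_\pm\mp\bar z_{\wp(t)}=O(\ve_1/\log t)$ for $|x|\le t/2$. At $|x|=t/2$,
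\[
\bar z_{\wp(t)}-\bar z_0=(\lambda-1)\log t+O(\ve_1/\log t).
\]
This proves the bound for $\lambda$. It follows that $\bar z_{\wp(t)}-\bar z_0(x-\tilde\xi)=O(\ve_1/\log t)$ for $|x|\le t/2$. For $|x|\ge t/4$ we have $\bar z_0(x)-\bar z_0(x-\tilde\xi)=O(|\tilde\xi|/t)$. With \eqref{dloc} near the neck, we obtain the bound for $\phi$. The bound for $D\phi$ follows from \eqref{par}, \eqref{M}, \eqref{dloc} and \eqref{wz}. For $t_0$ large, it improves $|\cU|_3\le\ve_1$.
\end{proof}

\subsection{Energy estimates}\label{s62}

\begin{lemma}\label{lem:en}
{\bf (Polynomial growth of the highest order energy)}
We have $\|\cU\|_{H^N(I_t)}\ls\ve_1t$.
\end{lemma}
\begin{proof}
For $t\le t_0+2$ this follows from the local theory. By \eqref{par} and mollification, $|\tilde\xi^{(j)}|\ls\ve_1/t$ for $2\le j\le N+3$. For $r\ge2t$, $\phi$ describes $\cC-\tilde\xi$, so that $|\cU|_{N+1}\ls\ve_1/r$. Hence the boundary and cutoff terms near $r=3t$ are harmless. All norms below are taken over $r\le3t$.

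\emph{Step 1: the coefficients.} Put $\mathsf P=|\p_t\phi|_2$ and $\mathsf Q=r^{-1}+|D\phi|_2$. We claim that
\begin{equation}\label{PQ}
\mathsf P\,\mathsf Q\ls\ve_1/t .
\end{equation}
For $r\le R$, $\phi$ is determined by $\sd$ and the parameters $\xi-\tilde\xi,\ell,\lambda,h$. Its derivatives in these parameters are $O(\log(2+r))$. By \eqref{par}, \eqref{B1} and \eqref{fast}, $\mathsf P\ls\ve_1\beta\log t+\ve_1t^{-1}R^{-10}$.

On the ends, $\p_t\phi$ equals $(\p_t+\dot{\tilde\xi}\cdot\nabla)z_\pm$ times a smooth bounded factor. For $r\ge R$ and $|x|\le t/2$, \eqref{M} gives $\mathsf P\ls\ve_1t^{-1+2\eta}$ and $\mathsf Q\ls R^{-1}$. For $|x|\ge t/2$, \eqref{wz} gives $\mathsf P\ls\ve_1t^{-1/2}$ and $\mathsf Q\ls t^{-1/2}$. This proves \eqref{PQ}.

Regard $\cL$ in \eqref{Lag} as a function of $W=(\phi,D\phi)$, $\dot{\tilde\xi}$ and the point of $\cC$. Primes denote derivatives in $W$. Each derivative in $\phi$ produces a factor $\kappa$. Also, $\cL$ is unchanged when both $D\phi$ and $\dot{\tilde\xi}\cdot\nu=O(\ve_1/r)$ change sign. Therefore $\cL'''=O(\mathsf Q)$. All higher derivatives are bounded, and differentiation in the point of $\cC$ at fixed $W$ gives $O(r^{-1})$.

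\emph{Step 2: elliptic estimate.} Let $Y_k=\|D\p_t^k\phi(t)\|_{L^2}$ and $Y^2=\sum_{k\le N}Y_k^2$. By \eqref{B1}, $\|\cU(t)\|_{L^2}\ls\ve_1t$. The equation reads
\[
\p_t^2\phi+H\phi=-\ddot{\tilde\xi}\cdot\nu+F,
\]
where $F$ vanishes to second order in $(\cU,D\cU,\dot{\tilde\xi},\ddot{\tilde\xi})$. By Moser's inequality, $\|F\|_{H^{N-1}(I_t)}\ls\ve_1\|\cU\|_{H^N(I_t)}+\ve_1t$. We apply the elliptic estimate for $\Delta_\cC$ repeatedly, trading two space derivatives for two time derivatives. After absorbing the small term, we get
\begin{equation}\label{ellN}
\|\cU\|_{H^N(I_t)}\ls\|Y\|_{L^2([t-1,t])}+\ve_1t .
\end{equation}

\emph{Step 3: time derivatives.} The equation is $\dive\cL_p=\cL_\phi$, where $p=D\phi$ and $\dive$ is the divergence on $\R\times\cC$. For $1\le k\le N$, put
\[
v=\p_t^k\phi,\qquad V=\p_t^kW,\qquad G=\p_t^k\cL'-\cL''V,\qquad e_k=\tfrac12\cL''(V,V)-\p_tv\,(\cL''V)_{p_0}.
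\]
Differentiate the equation $k$ times and multiply by $\p_tv$. Modulo a spatial divergence,
\[
\p_te_k=\tfrac12(\p_t\cL'')(V,V)+\p_tv\,(\dive G_p-G_\phi).
\]
Since $e_k=\frac12|Dv|^2-\kappa^2v^2+O(\ve_1|V|^2)$ and $\|v\|_{L^2}\le Y_{k-1}$, we have $Y_k^2\ls\int e_k+CY_{k-1}^2$. By Step 1, $|\p_t\cL''|\ls\ve_1/t$.

Consider a term of $\dive G_p-G_\phi$ that contains no derivative of $\dot{\tilde\xi}$. It is a product of $j\ge2$ factors $\p_t^{k_i}W$, with $k_i\ge1$ and $\sum k_i=k$, and of a derivative of $\cL$ of order $j+1$. At most one further derivative $D$ falls on one of them. At each point of $\cC$ we apply the Gagliardo--Nirenberg inequality on $[t-1,t]$ to the functions $\p_tW$ and $\p_tDW$. The product of the $j$ factors has $L^2$ norm at most
\[
C\mathsf P^{j-1}\big(\|\p_tW\|_{H^{k-1}}+\|\p_tDW\|_{H^{k-2}}\big).
\]
If $j=2$, the coefficient is $O(\mathsf Q)$, whether or not $D$ falls on it. If $j\ge3$, then $\mathsf P^{j-1}\ls\mathsf P\mathsf Q$. So \eqref{PQ} applies in both cases.

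Every other term contains a factor $\tilde\xi^{(j)}=O(\ve_1/t)$ with $j\ge2$. Its remaining factors are estimated in the same way. If there are none, the term has $L^2$ norm $O(\ve_1)$. Altogether,
\[
\|\dive G_p-G_\phi\|_{L^2(I_t)}\ls\frac{\ve_1}t\|\cU\|_{H^N(I_t)}+\ve_1 .
\]
Cover $[t_0+1,t]$ by unit intervals with bounded overlap, use \eqref{ellN}, and argue by induction on $k$. We get
\[
Y(t)^2\ls\ve_1^2t^2+\int_{t_0+1}^t\Big(\frac{\ve_1}sY(s)^2+\ve_1Y(s)\Big)ds .
\]
For $\ve_1$ small, Gronwall's inequality gives $Y\ls\ve_1t$. The lemma follows from \eqref{ellN}.
\end{proof}

For $t_0$ large, Lemma \ref{lem:en} improves the second bound in \eqref{B1}. With Lemmas \ref{lem:fast}, \ref{lem:mod} and \ref{lem:pw}, this proves Proposition \ref{prop}.

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\fa\in J=[-C_1\ve,C_1\ve]$, where $C_1$ is a large constant fixed before $t_0$. Let $T(\fa)$ be the supremum of the times up to which the solution exists and the bootstrap assumptions hold. Suppose that $T(\fa)<\infty$. By \eqref{B1} and the local theory, the solution extends beyond $T(\fa)$. By Proposition \ref{prop}, we must then have $\varrho^{(n)}=\pm\fh$ at $T(\fa)$. Let $J_\pm$ be the corresponding disjoint subsets of $J$.

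By \eqref{unst}, at the exit time $|\varrho^{(n)}|$ has derivative at least $\mu\fh/2$, while $\fh$ is decreasing. So the exit is transversal, and there is no earlier time with $|\varrho^{(n)}|=\fh$. By continuous dependence on the data, $J_+$ and $J_-$ are open in $J$.

We claim that $\pm C_1\ve\in J_\pm$. The linearized solution has growing part $(2\mu)^{-1}(\fa+O(\ve))e^{\mu(t-t_0)}\varphi_\mu$. The time derivatives of its remaining part are $O(C_1\ve)$, by conservation of energy, since $H\ge0$ on the orthogonal complement of $\varphi_\mu$. Thus on the fixed interval $t_0+1\le t\le t_0+2\mu^{-1}\log t_0$, \eqref{waist} gives
\[
\varrho^{(n)}=c(\fa+O(\ve))e^{\mu(t-t_0)}+O(C_1\ve)+O_{t_0}(\ve^2),\qquad c>0 .
\]
On this interval $\ve t_0^{1/2}\le\fh\le\ve t_0$, and for $t\le t_0+1$ we have $\varrho^{(n)}=O(C_1\ve)$. The claim follows, for $C_1$ and $t_0$ large and $\ve$ small.

Since $J$ is connected, some $\fa\in J$ has $T(\fa)=\infty$. The estimates \eqref{main} follow from \eqref{par} and \eqref{sup}, because replacing $\tilde\xi$ by $\xi$ changes $\phi$ and $D\phi$ by $O(\ve_1/\log t)$. We finally undo the cutoff on $[t_0,t_0+1]$ and translate the time by $t_0$.
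\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The statements on $\lambda$, $h$ and the neck follow from \eqref{sup} and \eqref{B2}. The limit $p$ exists by \eqref{mod} and Lemma \ref{lem:Vol}. Integration gives the formula for $\xi$.

To identify $p$ we use the horizontal momentum
\[
\mathbf P=\int_{\cS_t}\frac{\mathsf v\,\mathbf n'}{\sqrt{1-\mathsf v^2}},
\]
where $\mathsf v$ is the normal velocity and $\mathbf n'$ is the horizontal part of the unit normal. It is conserved by translation invariance. Indeed, far out the surface is $\cC$, whose horizontal flux through a circle vanishes by symmetry. Since $g$ is independent of $\theta$, the data give
\[
\mathbf P=\int\phi_1\nu'\,dA+O(\ve^2).
\]

Now let $t\to\infty$. The part with $|x-\xi|\le3$ contributes $o(1)$. On each sheet the density is $-\p_tz\,\nabla z/\sqrt{1-Q_0(z,z)}$. On $|x|\le t/2$ insert \eqref{dz}. Since $\p_t\bar z_{[t]}=-\ell\cdot\nabla\bar z_{[t]}$, the profile $\bar z_{[t]}$ contributes $\pi\ell\log t+o(1)$ per sheet. By \eqref{LW1} and \eqref{B3}, the other terms are bounded by
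\[
C\int_{|x|\le t/2}\big(\rho^{-1}a+a^2\big)dx=o(1),\qquad a=\frac{\ve_1}{t\log t}+\ve_1t^{-1+\eta}\rho^{-1/2}.
\]
On $|x|\ge t/2$ we use \eqref{wz}, together with $\p_t\bar z_0=0$ and $|\nabla\bar z_0|\ls t^{-1}$. This region contributes at most
\[
C\int_{t_0/2}^t\Big(\frac{\ve_1}{(tU)^{1/2}\log U}+\frac{\ve_1^2}{U\log^2U}\Big)dU\le o(1)+C\ve_1^2 .
\]
Hence $|\mathbf P-2\pi p|\ls\ve_1^2$. As $t_0$ is fixed, this proves \eqref{drift}.
\end{proof}

\end{document}
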